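\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\renewcommand{\AA}{\mathbb A}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Tr}{Tr}

\title{Unirationality of quartic fourfolds and the Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Tate conjecture for divisors on surfaces implies that a general quartic fourfold over $\Fp$ is unirational for $p\geq 5$, and that every smooth one is unirational once $p$ is large. This comes from a transfer principle for fibrations whose generic fiber need not have a point: under the same conjecture, every smooth quadric surface bundle over a rational surface is unirational, whatever the degree of its discriminant. The main step is unconditional. It shows that a Brauer class of order two on a double plane becomes the reduction of a Tate class on a double cover branched over a suitable conic.
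\end{abstract}

\maketitle

\section{Introduction}

Let $x$ be a general point of a general quartic hypersurface $X\subseteq \PP^{n+1}$. The lines meeting $X$ at $x$ with multiplicity at least three form a quadric $Q_x$ of dimension $n-2$. A general such line meets $X$ in one more point, and these points fill out $X$ as $x$ moves along a suitable rational surface. If $n\geq 5$, the Tsen--Lang theorem gives the family of quadrics a section, and one recovers Morin's theorem that $X$ is unirational (see \cite{CM,Cheng}). If $n=4$, the $Q_x$ are surfaces and there is no reason for a section to exist. Does the family inherit unirationality from its base all the same? We show that the Tate conjecture forces a positive answer over $\Fp$.

\begin{theorem}\label{thm:main}
Let $p\geq 5$, and assume the Tate conjecture for divisors on surfaces over $\Fp$. Then a general quartic hypersurface in $\PP^5$ over $\Fp$ is unirational. If $p$ exceeds an absolute constant, the same is true of every smooth quartic hypersurface in $\PP^5$.
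\end{theorem}

The unirationality of the general quartic fourfold is a classical question. As far as we know, it is open over $\CC$ and in every odd characteristic, and it had not been derived from any standard conjecture. It lies outside the range of the general results of Harris--Mazur--Pandharipande \cite{HMP}, Beheshti--Riedl \cite{BR} and Cheng \cite{Cheng}. Theorem~\ref{thm:main} falls short of a full solution: it is conditional, and it says nothing over $\CC$. For each quartic we use the Tate conjecture for a single class on a single surface, and we do not know how to remove this use.

Behind Theorem~\ref{thm:main} is a transfer principle. Erman and Riedl \cite{ER} show that unirationality passes from a variety to its preimage under a map given by forms of high collective strength. The fibers of such a map have very large dimension, and the proof starts from a linear space common to all of them. Our result concerns quadrics of the largest dimension for which even a point is not guaranteed.

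\begin{theorem}[Transfer principle for quadric surfaces]\label{thm:transfer}
Let $p$ be odd, and assume the Tate conjecture for divisors on surfaces over $\Fp$. Let $Y\to S$ be a quadric surface bundle over a smooth projective rational surface over $\Fp$. If $Y$ is smooth, then $Y$ is unirational.
\end{theorem}

For instance, this applies to every smooth divisor of bidegree $(d,2)$ in $\PP^2\times\PP^3$, for every $d$. Massarenti \cite{Mas} proved unirationality unconditionally for smooth quadric surface bundles over $\PP^2$ with discriminant of degree at most $12$. In Theorem~\ref{thm:transfer} there is no bound on the degree.

A section of a quadric surface bundle is obstructed by a Brauer class on a double cover of the base. We must kill this class by a base change that keeps the base rational. The following statement, which assumes no conjecture, shows where to look.

\begin{theorem}\label{thm:conic}
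Let $p$ be odd, let $\Delta$ be a squarefree ternary form of positive even degree over $\Fp$, and let $T$ be the minimal resolution of the double plane $z^2=\Delta$. For every $\alpha\in\Br(T)[2]$ there is a smooth conic $\{B=0\}$, transverse to $\{\Delta=0\}$, with the following property. On the double cover $T_B$ of $T$ given by $w^2=B$, the pullback of $\alpha$ is the image of a Tate class under
\[
H^2(T_B,\ZZ_2(1))\longrightarrow H^2(T_B,\mu_2)\longrightarrow \Br(T_B).
\]
\end{theorem}

The Tate classes come from parity: an orthogonal matrix of odd size has $1$ or $-1$ as an eigenvalue. This source of Tate classes is well known (see \cite{dJK}). The idea of steering such classes into a prescribed congruence class by means of monodromy and Chebotarev's theorem goes back to Schoen's work on one-cycles \cite{Schoen}. Frei, Hassett and V\'arilly-Alvarado \cite{FHV} use the same mechanism to kill Brauer classes on K3 surfaces modulo many primes, and so obtain rational reductions of cubic fourfolds. In their work the fourfold varies with the prime. Our contribution is to fix the fourfold and vary a rational cover of its base, and to show that modulo $2$ the fixed Brauer class comes from the part of the cohomology that moves. The construction with triply tangent lines is classical; see \cite{Segre}, \cite[\S9]{IM} and \cite{Cheng}.

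We collect preliminaries in \S\ref{sec:background}, and in \S\ref{sec:ram} we make the Brauer class unramified by a first base change. Theorem~\ref{thm:conic} is proved in \S\ref{sec:tate}, Theorem~\ref{thm:transfer} in \S\ref{sec:bundles}, and Theorem~\ref{thm:main} in \S\ref{sec:quartics}.

\section{Background and definitions}\label{sec:background}

We work over $k=\Fp$ with $p$ odd, unless stated otherwise. A variety is \emph{unirational} if it is dominated by a rational variety, and \emph{general} refers to a dense Zariski open set. Cohomology is \'etale, and $\ZZ_2$, $\QQ_2$ are the $2$-adic integers and numbers.

\begin{defn}
Let $T$ be a smooth projective surface over $k$, and choose a model of $T$ over a finite field. A class in $H^2(T,\QQ_2(1))$ is a \emph{Tate class} if a positive power of Frobenius fixes it. A class in $H^2(T,\ZZ_2(1))$ is a Tate class if its rational image is one. The \emph{Tate conjecture} for $T$ states that divisor classes span the space of Tate classes in $H^2(T,\QQ_2(1))$.
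\end{defn}

These notions do not depend on the model, and every divisor class is a Tate class. We refer to \cite{Tate} for the conjecture. It will enter only through the next lemma.

\begin{lemma}\label{lem:tate}
If the Tate conjecture holds for $T$, then every Tate class in $H^2(T,\ZZ_2(1))$ maps to zero in $\Br(T)[2]$.
\end{lemma}
\begin{proof}
By the Kummer sequence, the cokernel of $\NS(T)\otimes\ZZ_2\to H^2(T,\ZZ_2(1))$ is the Tate module of $\Br(T)$, which is torsion-free. So a Tate class lies in $\NS(T)\otimes\ZZ_2$, and its reduction modulo $2$ is the class of a divisor.
\end{proof}

We use the following standard facts about Brauer classes of order $2$; see \cite{CTS}. A class on the function field of a smooth variety extends to the variety exactly when its residues along all prime divisors vanish. Under an extension of discretely valued fields, the residue is restricted and multiplied by the ramification index. We call a class on a function field \emph{unramified} if its residue vanishes at every divisorial valuation.

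A \emph{quadric surface bundle} over $S$ is the zero scheme $Y\subseteq\PP(\mathcal E)$ of a nonzero quadratic form on a rank four bundle $\mathcal E$ with values in a line bundle. Up to a scalar, a nondegenerate form of rank four over a field $K\supseteq k$ can be written as
\[
\varphi=\langle 1,-a,-b,ab\Delta\rangle .
\]
We call $\Delta$ its \emph{discriminant}, and we call the quaternion class $\alpha=(a,b)\in\Br(K(\sqrt\Delta))$ its \emph{Clifford class}.

\begin{lemma}\label{lem:clifford}
For a field extension $K'/K$, the form $\varphi$ is isotropic over $K'$ if and only if $(a,b)$ splits over $K'(\sqrt\Delta)$.
\end{lemma}
\begin{proof}
Over $K'(\sqrt\Delta)$, the form $\varphi$ is the norm form of $(a,b)$, so it is isotropic there exactly when $(a,b)$ splits. Suppose that $\varphi$ is anisotropic over $K'$ but has a nonzero isotropic vector $x+y\sqrt\Delta$. Then $x$ and $y$ are orthogonal and $\varphi(x)=-\Delta\varphi(y)\neq0$. The orthogonal complement of their span has determinant $-1$ up to squares, so it is isotropic over $K'$. This is a contradiction.
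\end{proof}

\begin{defn}
Let $S$ be a smooth projective surface. A nondegenerate quadratic form over $k(S)$ is \emph{locally isotropic on $S$} if it is isotropic over the completion of $k(S)$ along each irreducible curve in $S$.
\end{defn}

\begin{lemma}\label{lem:local}
Let $Y$ be a quadric surface bundle over the complement of a finite set in a smooth projective surface $S$.
\begin{enumerate}
\item If the generic fiber has rank four and all but finitely many fibers have rank at least three, then the generic form is locally isotropic on $S$.
\item The hypotheses of (1) hold if $Y$ is smooth.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the fiber over the generic point of a curve $C$ contains a smooth conic over $k(C)$. By Tsen's theorem the fiber has a smooth $k(C)$-point, and this lifts to the completion by Hensel's lemma.

For (2), write $Y$ locally as $y^tA(u,v)y=0$. Suppose that $A$ has constant rank at most two along a smooth piece $\{u=0\}$ of a curve. At a point of this piece, each $y\in\ker A$ extends to a section of the kernel along the curve. Differentiating $Ay=0$ gives $y^t(\partial_vA)y=0$. Since $\dim\ker A\geq2$, we can choose $y\neq0$ in the kernel with $y^t(\partial_uA)y=0$ as well, and this is a singular point of $Y$. If the generic rank is less than four, the same differentiation applies to both $u$ and $v$ at a general point, and again $Y$ is singular.
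\end{proof}

\section{Removing ramification}\label{sec:ram}

Local isotropy on $S$ says nothing about the exceptional curves of blowups of $S$, and the Clifford class may ramify there. One cyclic cover removes this ramification.

\begin{prop}\label{prop:ram}
Let $S$ be a smooth projective rational surface, and let $\varphi$ be a form of rank four that is locally isotropic on $S$. There is a rational function field $K'\supseteq k(S)$, of degree a power of $2$ over $k(S)$, such that the Clifford class of $\varphi$ is unramified on $K'(\sqrt\Delta)$.
\end{prop}
\begin{proof}
The hypothesis survives blowing down, so we may assume that $S$ is $\PP^2$ or a Hirzebruch surface. Let $T\to S$ be a smooth projective model of $L=k(S)(\sqrt\Delta)$, and let $E\subseteq T$ be the ramification divisor of the Clifford class $\alpha$. By Lemma~\ref{lem:clifford}, $\alpha$ vanishes over the completion of $L$ along any curve that is not contracted in $S$. So $E$ maps to a finite set $Z\subseteq S$.

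Remove from $S$ a general line, or a general fiber and a general very ample section. This leaves an open set $\AA^2$ containing $Z$. Choose coordinates $x,t$ on it with $t$ injective on $Z$, and a polynomial $h=x-g(t)$ vanishing on $Z$. After blowing up $T$ above $Z$, we may assume that the zero locus of $h$ has simple normal crossings near the preimage of $Z$. The ramification divisor $E$ still lies above $Z$, so $h$ vanishes on it. Let $N$ be a power of $2$ larger than every multiplicity in the divisor of zeros of $h$ on $T$, and put $K'=k(h^{1/N},t)$.

Let $\nu$ be a divisorial valuation of $L'=K'(\sqrt\Delta)$. If its center on $T$ is not in $E$, then $\alpha$ has no residue at $\nu$. Suppose that the center is the generic point of a component $C$ of $E$, and let $e$ be the ramification index. Then $N$ divides $e\operatorname{ord}_C(h)$, while $0<\operatorname{ord}_C(h)<N$. So $e$ is even and the residue vanishes.

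It remains to treat a center that is a closed point $P\in E$. The henselization $\mathcal O$ of $\mathcal O_{T,P}$ maps to the completion $L'_\nu$. In suitable local parameters, $h$ is a unit times $u^iv^j$ with $i>0$ and $j\geq0$. The class $\alpha$ comes from $H^2(\mathcal O[1/h],\mu_2)$. This group is zero if $j=0$ and is generated by the symbol $(u,v)$ if $j>0$. In the second case write $(i,j)=2^s(i',j')$ with $i'$ or $j'$ odd, so that $2^{s+1}$ divides $N$. Units of $\mathcal O$ are $N$-th powers, so $u^iv^j$ is an $N$-th power in $L'_\nu$. As $k$ is algebraically closed, $u^{i'}v^{j'}$ is then a square. Thus one of $u$, $v$, $uv$ is a square in $L'_\nu$. Since $-1$ is also a square, $(u,v)$ splits in each case.
\end{proof}

\section{Tate classes and a proof of Theorem~\ref{thm:conic}}\label{sec:tate}

Fix $\Delta$, $T$ and $\alpha$ as in Theorem~\ref{thm:conic}. Put $D=\{\Delta=0\}$, and choose a lift $a\in H^2(T,\mu_2)$ of $\alpha$. Let $\cU\subseteq\AA^6$ be the dense open set of ternary quadratic forms $B$ that define a smooth conic meeting $D$ transversally, at smooth points of $D$. For $B\in\cU$, let $S_B\subseteq\PP^3$ be the smooth quadric $w^2=B$, and let
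\[
\pi\colon T_B=T\times_{\PP^2}S_B\longrightarrow T .
\]
This double cover is branched along the preimage $R$ of the conic, which is a smooth connected curve. We also write $R$ for the ramification curve in $T_B$. The surfaces $T_B$ are connected and form a smooth projective family over $\cU$. They carry commuting involutions $\sigma\colon w\mapsto -w$ and $\iota\colon z\mapsto -z$.

Let $\Xi\subseteq T_B$ be the preimage of the singular locus of $D$. It consists of two copies of the exceptional locus of $T$. In $H_B=H^2(T_B,\QQ_2(1))$, let $E_B$ be the span of the components of $\Xi$. Their intersection matrix is negative definite, so $H_B=E_B\oplus E_B^\perp$. Define
\[
V_B=\{v\in E_B^\perp : \sigma v=\iota v=-v\},\qquad A_B=E_B+H_B^{\iota}.
\]
The cup product is nondegenerate on $V_B$. The space $A_B$ is spanned by divisor classes. Indeed, after blowing up the isolated fixed points of $\iota$, the quotient by $\iota$ is a smooth surface birational to $S_B$, and the second cohomology of a rational surface is algebraic.

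\begin{example}
The idea is easiest to see when $D$ is smooth of degree $2m$. Then $\dim V_B$ is the Euler characteristic of the complement of $D\cup\{B=0\}$ in $\PP^2$, which is $4m^2-2m+1$. This is odd. Frobenius is an isometry of $V_B$, so it has an eigenvector with eigenvalue $\pm1$, and every $V_B$ contains a nonzero Tate class. We will show that $\pi^*\alpha$ comes from a class in $V_B+A_B$, and that by varying $B$ we can bring a Tate class $2$-adically close to any given vector.
\end{example}

\begin{lemma}\label{lem:lift}
Let $B\in\cU$.
\begin{enumerate}
\item The involution $\sigma$ acts trivially on $H^1(T_B,\QQ_2)$ and $H^3(T_B,\QQ_2)$.
\item There is a class $b\in H^2(T_B,\ZZ_2(1))$ whose reduction modulo $2$ is $\pi^*a$ or $\pi^*a+[R]$, and whose image in $H_B$ lies in $V_B+A_B$.
\end{enumerate}
\end{lemma}
\begin{proof}
The surface $T\setminus R$ is proper over the affine surface $\{B\neq0\}\subseteq\PP^2$. The fibers have dimension at most one, and all but finitely many are finite. Artin vanishing and the Leray spectral sequence therefore give $H^3(T\setminus R,\mu_2)=0$. On $T\setminus R$, let $\cL$ be the kernel of the trace map $\pi_*\ZZ_2(1)\to\ZZ_2(1)$. Then $\cL/2\cL=\mu_2$, and the inclusion of $\cL$ reduces to the pullback map $\mu_2\to\pi_*\mu_2$. The finitely generated $\ZZ_2$-module $H^3(T\setminus R,\cL)$ is zero modulo $2$, so it is zero.

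It follows that $H^3(T_B\setminus R,\QQ_2)$ has no $\sigma$-anti-invariant part. The kernel of the restriction from $H^3(T_B,\QQ_2)$ comes from $H^1(R,\QQ_2(-1))$, on which $\sigma$ acts trivially. This proves (1) for $H^3$, and Poincar\'e duality gives it for $H^1$.

It also follows that the restriction of $a$ lifts to $H^2(T\setminus R,\cL)$. This gives a class $b^\circ$ in $H^2(T_B\setminus R,\ZZ_2(1))$ that reduces to $\pi^*a$ and satisfies $\sigma b^\circ=-b^\circ$. Consider the Gysin sequence
\[
\ZZ_2\cdot[R]\longrightarrow H^2(T_B,\ZZ_2(1))\longrightarrow H^2(T_B\setminus R,\ZZ_2(1))\longrightarrow H^1(R,\ZZ_2).
\]
The last group is torsion-free and fixed by $\sigma$, so $b^\circ$ maps to zero there and extends to a class $b$ on $T_B$. The same sequence with $\mu_2$ coefficients shows that $b$ has the required reduction. Finally, $b+\sigma b$ is a multiple of $[R]$, which lies in $H_B^\iota$, and the anti-invariant class $b-\sigma b$ lies in $E_B+H_B^\iota+V_B$.
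\end{proof}

Choose a finite field $\FF_{q_0}$ over which $\Delta$ and $T$ are defined and whose Galois group fixes $a$. Then the $V_B$ and the $A_B$ form lisse sheaves on $\cU$ over $\FF_{q_0}$, and $\pi^*a$ and $[R]$ are invariant under monodromy. Fix a base point $B_0\in\cU(k)$ and put $V=V_{B_0}$. Let
\[
\Gamma_0\subseteq\Gamma\subseteq O(V)
\]
be the images of the geometric and the arithmetic fundamental group of $\cU$. The sheaf $(V_B)$ is pure of weight zero. By Deligne's theorems \cite[3.4.1(iii), 1.3.9]{WeilII}, $V$ is therefore a semisimple representation of $\Gamma_0$, and the Lie algebra $\fg$ of the Zariski closure of $\Gamma_0$ is semisimple (possibly zero).

\begin{lemma}\label{lem:monodromy}
The group $\Gamma_0$ contains a reflection and acts absolutely irreducibly on $V$.
\end{lemma}
\begin{proof}
Choose coordinates so that the line pair $x_1x_2=0$ is transverse to $D$ and its node is not on $D$. Consider the forms $B=x_1x_2+\lambda x_0^2$ near $\lambda=0$. The surfaces $T_B$ form a family with regular total space. Its special fiber is smooth except for two ordinary double points, which $\iota$ exchanges. By the Picard--Lefschetz formula \cite[Expos\'e XV]{SGA7}, some element of inertia acts on $H_B$ as the product of the reflections in two orthogonal vanishing cycles $\delta$ and $\iota\delta$, each of square $-2$. Inertia acts trivially on $H_B^\sigma$, which comes from $T$. It also acts trivially on $E_B$, because the components of $\Xi$ extend across $\lambda=0$. Hence $\delta$ and $\iota\delta$ are orthogonal to both spaces. So $\delta-\iota\delta$ lies in $V_B$, and our element acts on $V_B$ as the reflection in this vector.

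For irreducibility we use the mean square criterion, as in \cite[Chapter 7]{Katz}. Fix an embedding $\overline\QQ_2\subseteq\CC$. Let $q$ be a power of $q_0$, and let $\chi$ be the quadratic character of $\FF_q$, with $\chi(0)=0$. For any $B\in\AA^6(\FF_q)$, put
\[
s(B)=\sum_{P\in\PP^2(\FF_q)}\chi\bigl(\Delta(P)B(P)\bigr).
\]
Now let $B\in\cU(\FF_q)$, with geometric Frobenius $F_B$, and consider the part of cohomology on which both $\sigma$ and $\iota$ act by $-1$. By the trace formula, the alternating trace of $F_B$ on this part of $H_c^*(T_B\setminus\Xi,\QQ_2)$ is $s(B)$. For $T_B$ this part lies in degree two, by Lemma~\ref{lem:lift}(1). The restriction $H_B\to H^2(\Xi,\QQ_2(1))$ is surjective with kernel $E_B^\perp$, and $H^0(\Xi)$ and $H^1(\Xi)$ contribute $O(q^{1/2})$ uniformly in $B$. Thus
\[
q\Tr(F_B\mid V_B)=s(B)+O(q^{1/2}).
\]
If $P\neq P'$, the linear map $B\mapsto(B(P),B(P'))$ is surjective, so $\sum_B\chi(B(P)B(P'))=0$, where $B$ runs over $\AA^6(\FF_q)$. Expanding the square gives $\sum_Bs(B)^2\leq q^6(q^2+q+1)$, and hence
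\[
q^{-6}\sum_{B\in\cU(\FF_q)}|\Tr(F_B\mid V_B)|^2\leq1+o(1).
\]
On the other hand, the trace formula on $\cU$ and Deligne's bound \cite[3.3.1]{WeilII} give
\[
q^{-6}\sum_{B\in\cU(\FF_q)}\Tr(F_B\mid V_B)^2=\Tr\bigl(F_q\mid(V\otimes V)_{\Gamma_0}\bigr)+O(q^{-1/2}).
\]
The Frobenius eigenvalues on the coinvariants $(V\otimes V)_{\Gamma_0}$ have absolute value one, so along some sequence of $q$ the trace tends to the dimension. The coinvariants therefore have dimension at most one. They are dual to $\operatorname{End}_{\Gamma_0}(V)$, and $V$ is nonzero and semisimple. So $V$ is absolutely irreducible.
\end{proof}

We do not need to determine the monodromy group, since the two properties above already let us place an eigenvector where we like. The first half of the next proof is a variant of Deligne's analysis of groups generated by reflections \cite[\S4.4]{WeilII}. For the second half, compare \cite{Schoen,FHV}.

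\begin{lemma}\label{lem:group}
For every nonempty $2$-adically open set $\Omega\subseteq V$, there is a nonempty open set $\Theta\subseteq\Gamma$ such that each element of $\Theta$ has a positive power fixing some vector of $\Omega$.
\end{lemma}
\begin{proof}
Suppose first that $\fg=0$, so that $\Gamma_0$ is finite. Its centralizer in $\Gamma$ has finite index, because $\Gamma_0$ is normal. By Lemma~\ref{lem:monodromy} this centralizer lies in $\{\pm1\}$. So $\Gamma$ is finite, and we take $\Theta=\Gamma$.

Now suppose that $\fg\neq0$. The Lie algebra of the $2$-adic Lie group $\Gamma_0$ has algebraic hull $\fg$, so it contains $[\fg,\fg]=\fg$ \cite[Corollary 7.9]{Borel}. Thus $\Gamma_0$ contains the exponential of every sufficiently small element of $\fg$.

Identify $\mathfrak{so}(V)$ with $\bigwedge^2V$ by $(x\wedge y)(z)=(x,z)y-(y,z)x$. Let $\delta$ be a vector whose reflection lies in $\Gamma_0$. Decomposing $\fg$ under this reflection gives
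\[
\fg=\fg^+\oplus(\delta\wedge W)
\]
for a subspace $W\subseteq\delta^\perp$, where $\fg^+$ kills $\delta$ and preserves $W$. So $V_1=\QQ_2\delta\oplus W$ is a $\fg$-submodule. The identity $[\delta\wedge w,\delta\wedge w']=(\delta,\delta)\,w\wedge w'$ shows that $\bigwedge^2V_1\subseteq\fg$. We have $W\neq0$, since otherwise $\fg$ would kill the $\Gamma_0$-orbit of $\delta$, which spans $V$.

We claim that $V_1$ is nondegenerate. Its radical lies in $W$ and has a $\fg$-stable complement $V'$ in $V_1$. Choose $z\in V'$ with $(\delta,z)\neq0$. For $r$ in the radical, the vector $(\delta\wedge r)(z)=(\delta,z)r$ lies in $V'$, and so $r=0$. This proves the claim. Since the semisimple algebra $\fg$ surjects onto $\mathfrak{so}(V_1)$, we have $\dim V_1\geq3$, and $V_1$ is an irreducible $\fg$-module.

The group $\Gamma$ normalizes $\Gamma_0$ and $\fg$, so every $\Gamma$-translate of $V_1$ has the same properties. If $V_i$ and $V_j$ are distinct translates, then $\bigwedge^2V_i$ maps $V_j$ into $V_i\cap V_j=0$, which forces $V_i\perp V_j$. We obtain an orthogonal decomposition
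\[
V=V_1\oplus\dots\oplus V_n
\]
whose summands are permuted by $\Gamma$. For each $i$ we have $\mathfrak{so}(V_i)\subseteq\fg$, and $V_i$ contains a vector $\delta_i$ whose reflection lies in $\Gamma_0$.

For $v=\sum v_i$ with $v_i\in V_i$, let $P_i$ be the span of $v_i$ if $\dim V_i$ is odd, and the span of $v_i$ and $\delta_i$ if $\dim V_i$ is even. As $\Omega$ is Zariski dense, we can choose $v\in\Omega$ so that each $P_i$ is a nondegenerate line or plane, respectively. The orthogonal complement of $P_i$ in $V_i$ has even dimension, so it is an orthogonal sum of nondegenerate planes. Rotate each of these planes by a nontrivial rotation close to the identity, and compose with the reflections in the $\delta_i$ for which $\dim V_i$ is even. This gives an element $\gamma\in\Gamma_0$ with
\[
\ker(\gamma^2-1)=P_1\oplus\dots\oplus P_n\ni v .
\]

Any $\gamma'\in\Gamma$ close enough to $\gamma$ preserves each $V_i$ and has the same determinant on it as $\gamma$. An isometry of determinant $1$ in odd dimension has the eigenvalue $1$, and an isometry of determinant $-1$ in even dimension has both eigenvalues $1$ and $-1$. So $\ker(\gamma'^2-1)$ has dimension at least $\sum\dim P_i$, and by semicontinuity equality holds near $\gamma$. The kernel therefore varies continuously near $\gamma$, and it meets $\Omega$ for all $\gamma'$ in a neighborhood $\Theta$ of $\gamma$.
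\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conic}]
Let $b\in H^2(T_{B_0},\ZZ_2(1))$ be the class from Lemma~\ref{lem:lift}(2), and write its rational image as $v+c$ with $v\in V$ and $c\in A_{B_0}$. Let $\Lambda\subseteq H_{B_0}$ be the image of integral cohomology. Apply Lemma~\ref{lem:group} to $\Omega=V\cap(v+2\Lambda)$ to obtain an open set $\Theta$.

By Chebotarev's theorem, there are a closed point $B$ of $\cU$ and an \'etale path from $B_0$ to a geometric point above $B$ such that the resulting Frobenius element lies in $\Theta$. A power of it fixes some $v'\in\Omega$. Adding twice an integral class to $b$, we obtain a class $b'$ with the same reduction modulo $2$ and with rational image $v'+c$.

Transport $b'$ to $T_B$ along the path. There $v'$ is a Tate class by construction, and $c$ is a Tate class because $A_B$ is spanned by divisors. So $b'$ is a Tate class. Its reduction is still $\pi^*a$ or $\pi^*a+[R]$, and both of these map to $\pi^*\alpha$ in $\Br(T_B)$.
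\end{proof}

\begin{remark}
This is the step that needs $k=\Fp$. Over $\CC$ one would look for $B$ in a Noether--Lefschetz locus, in the spirit of \cite{HPT}. For $D$ smooth of degree $2m$, such a locus has expected codimension $\binom m2$, while conics move in a family of dimension five. Over $\Fp$, the parity argument needs no relation between these two numbers.
\end{remark}

\section{Unirationality of quadric surface bundles}\label{sec:bundles}

For the application to quartics we need a version of Theorem~\ref{thm:transfer} that allows the total space to be singular.

\begin{theorem}\label{thm:isotropic}
Assume the Tate conjecture for surfaces over $k$. Let $S$ be a smooth projective rational surface, and let $\varphi$ be a form of rank four that is locally isotropic on $S$. Then $\varphi$ becomes isotropic over a rational function field $K''$ whose degree over $k(S)$ is a power of $2$. In particular, any fourfold fibered over $S$ with generic fiber $\{\varphi=0\}$ is unirational.
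\end{theorem}
\begin{proof}
Let $K'\cong k(\PP^2)$ be the field from Proposition~\ref{prop:ram}. If the discriminant is a square in $K'$, then the Clifford class lies in $\Br(\PP^2)=0$, and Lemma~\ref{lem:clifford} lets us take $K''=K'$.

Otherwise $K'(\sqrt\Delta)$ is the function field of a surface $T$ as in Theorem~\ref{thm:conic}, and the Clifford class $\alpha$ lies in $\Br(T)[2]$. Let $B$ be given by that theorem. By Lemma~\ref{lem:tate} for $T_B$, the class $\alpha$ vanishes over $k(T_B)=k(S_B)(\sqrt\Delta)$. By Lemma~\ref{lem:clifford}, $\varphi$ is isotropic over $K''=k(S_B)$. This field is rational because $S_B$ is a smooth quadric.

In either case $\{\varphi=0\}$ is a smooth quadric with a point over $K''$, so it is rational over $K''$. Its function field over $K''$ is then rational over $k$, and it contains the function field of the fourfold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
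By Lemma~\ref{lem:local}, the generic form of $Y$ is nondegenerate and locally isotropic on $S$. Now apply Theorem~\ref{thm:isotropic}.
\end{proof}

\begin{remark}
The method does not reach conic bundles. The norm form of the generic fiber of a conic bundle fails to be locally isotropic along the ramification curve. Tate classes only affect unramified Brauer classes, and Proposition~\ref{prop:ram} only removes ramification that lies above points of $S$.
\end{remark}

\section{Quartic fourfolds}\label{sec:quartics}

From now on $p\geq5$. Let $X=\{f=0\}\subseteq\PP^5$ be a smooth quartic, and expand
\[
f(x+\lambda y)=f(x)+\lambda f_1(x,y)+\lambda^2f_2(x,y)+\lambda^3f_3(x,y)+\lambda^4f(y).
\]
For $x\in X$, the polynomial $f_2(x,\cdot)$ induces a quadratic form $\varphi_x$ on the four-dimensional space $\{y:f_1(x,y)=0\}/kx$. This is the second fundamental form. Its zero locus $Q_x\subseteq\PP^3$ parametrizes the lines meeting $X$ with multiplicity at least three at $x$, and the $Q_x$ form a quadric surface bundle over $X$. Taking the fourth point of intersection defines
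\[
\rho_x\colon Q_x\dashrightarrow X,\qquad \rho_x(y)=f(y)\,x-f_3(x,y)\,y,
\]
which is regular at every line not contained in $X$. Let $\Sigma_i\subseteq X$ be the locus where $\varphi_x$ has corank at least $i$.

In coordinates where $x=[1,0,\dots,0]$, we can write
\begin{equation}\label{eq:taylor}
f=x_0^3\,\ell+x_0^2\,g_2+x_0\,g_3+g_4,
\end{equation}
where $\ell\neq0$ and the $g_i$ are forms in $x_1,\dots,x_5$. Then $\varphi_x$ is the restriction of $g_2$ to $\{\ell=0\}$, and the lines in $X$ through $x$ are given by $\ell=g_2=g_3=g_4=0$.

\begin{defn}
A smooth quartic fourfold is \emph{admissible} if $\dim\Sigma_i\leq4-i$ for $1\leq i\leq4$, and only finitely many of its lines pass through a general point.
\end{defn}

\begin{lemma}\label{lem:admissible}
A general quartic fourfold over $k$ is admissible. If $p$ exceeds an absolute constant, then every smooth quartic fourfold over $k$ is admissible.
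\end{lemma}
\begin{proof}
Consider the irreducible variety of pairs consisting of a quartic and a smooth point on it. In \eqref{eq:taylor}, the restrictions of $g_2,g_3,g_4$ to $\{\ell=0\}$ are arbitrary forms in four variables. So the pairs of corank at least $i$ have codimension $\binom{i+1}2\geq i$, and a general pair has finitely many lines through the point. The first statement follows.

Next we check that every smooth quartic fourfold in characteristic zero is admissible. The Gauss map is finite, and its differential at $x$ has the same rank as $\varphi_x$. Its restriction to a component of $\Sigma_i$ is generically unramified, so that component has dimension at most $4-i$. Every line through a general point is free \cite[II.3.11]{Kollar}. Its normal bundle has degree zero and is therefore trivial, so there are finitely many such lines.

By semicontinuity of fiber dimension, the quartics that are not admissible form a closed subset of the parameter scheme of smooth quartics over $\ZZ[1/6]$. Its image in $\operatorname{Spec}\ZZ[1/6]$ is constructible and misses the generic point, so it is finite.
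\end{proof}

Let $I\subseteq X\times X$ be the locus of pairs $(x,y)$ with $f_1(x,y)=f_2(x,y)=0$. We write $W_x$ for its fiber over $x$ in the first factor and $W^y$ for its fiber over $y$ in the second.

\begin{lemma}\label{lem:fibers}
Let $x\in X$.
\begin{enumerate}
\item The varieties $W_x$ and $W^x$ have dimension at most three. If $\varphi_x\neq0$, they have pure dimension two.
\item Suppose that $\varphi_x$ is nondegenerate and that only finitely many lines of $X$ pass through $x$. Then $\rho_x$ is defined outside a finite set, it is injective outside $\rho_x^{-1}(x)$, and the closure of its image is $W_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the coordinates of \eqref{eq:taylor}, we have
\[
W_x=X\cap\{\ell=g_2=0\},\qquad W^x=X\cap\{3x_0\ell+g_2=x_0g_2+g_3=0\}.
\]
In each pair the first equation is nonzero on $X$, which gives the bound three. If $\varphi_x\neq0$, then $\ell$ does not divide $g_2$, so the first pair is coprime. Moreover $3x_0\ell+g_2$ is then irreducible, and it does not divide $x_0g_2+g_3$, since comparing coefficients of $x_0$ would give $\ell\mid g_2$. So the second pair is coprime too. The homogeneous coordinate ring of $X$ is factorial by the Grothendieck--Lefschetz theorem, and it agrees with the polynomial ring in degrees at most three. Both pairs therefore remain coprime in it, and this proves (1).

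For (2), any point $y\neq x$ of $W_x$ determines a line $\overline{xy}\in Q_x$. Unless this line lies in $X$, it is the unique point of $Q_x$ that $\rho_x$ sends to $y$. So $W_x$ is the union of the image of $\rho_x$, the point $x$, and finitely many lines. Since $W_x$ has pure dimension two, it is the closure of the image.
\end{proof}

\begin{theorem}\label{thm:admissible}
Assume the Tate conjecture for surfaces over $k$. Then every admissible quartic fourfold over $k$ is unirational.
\end{theorem}
\begin{proof}
Let $X^\circ\subseteq X$ be the dense open set of points that satisfy the hypotheses of Lemma~\ref{lem:fibers}(2). The locus $\Sigma_4$, where $\varphi_x=0$, is finite. By Lemma~\ref{lem:fibers}(1) applied to the fibers $W^y$, the pairs $(x,y)\in I$ with $y\notin X^\circ$ form a set of dimension at most five, and those with $y\in\Sigma_2$ form a set of dimension at most four. We can therefore fix a general point $x\in X^\circ$ such that $W_x$ meets $X^\circ$ and $W_x\cap\Sigma_2$ is finite.

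Let $S$ be the smooth quadric surface $Q_x$. Pulling back the second fundamental form by $\rho_x$ gives a quadric surface bundle over the complement of a finite set in $S$. Its generic fiber has rank four, because $W_x$ meets $X^\circ$. Since $x\notin\Sigma_2$, Lemma~\ref{lem:fibers}(2) shows that $\rho_x^{-1}(\Sigma_2)$ is finite. By Lemma~\ref{lem:local}(1), the generic form is locally isotropic on $S$. Theorem~\ref{thm:isotropic} now shows that the restriction $Y$ of this bundle to $S^\circ=\rho_x^{-1}(X^\circ)$ is unirational.

The maps $\rho_{x'}$, for $x'\in\rho_x(S^\circ)$, fit together into a rational map $Y\dashrightarrow X$. The closure of its image contains $W_{x'}$ for all $x'$ in a dense open subset $W^\circ$ of $W_x$. For any $y\in X$, the two equations $f_1(\cdot,y)=f_2(\cdot,y)=0$ have a common solution on the projective surface $W_x$. Thus
\[
X=\bigcup_{x'\in W_x}W_{x'} .
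\]
The set $W_x\setminus W^\circ$ has dimension at most one. Its points outside $\Sigma_4$ contribute surfaces to this union, and its finitely many points in $\Sigma_4$ contribute at most threefolds. So the $W_{x'}$ with $x'\notin W^\circ$ cover a set of dimension at most three. It follows that $Y\dashrightarrow X$ is dominant, and $X$ is unirational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Lemma~\ref{lem:admissible} with Theorem~\ref{thm:admissible}.
\end{proof}

\end{document}
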